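# Random walks on torus and random interlacements: continuity and critical window in planar sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge3$ we describe the critical regime of the vacant set of a random walk on the $d$-dimensional discrete torus, seen in a two-dimensional coordinate plane. The density of the largest component converges, uniformly in time and at a polynomial rate, to a Hölder continuous function. The fragmentation takes place in a polynomially narrow window. For random interlacements we prove that the critical vacant set does not percolate in the plane, has the box-crossing property and has polynomially decaying arms. The main tool is a soft local time estimate which allows decoupling without a change of level.

## 1. Introduction

Let $X_n$ be the simple random walk on $\mathbb T_N^d=(\mathbb Z/N\mathbb Z)^d$, $d\ge3$, started from the uniform distribution, and let
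$$\mathcal V_N^u=\mathbb T_N^d\setminus\{X_0,\dots,X_{\lfloor uN^d\rfloor}\}.$$
This paper is about the moment at which this set falls apart.

The problem goes back to Benjamini and Sznitman [BS08]. Sznitman [Szn10] introduced the random interlacements $\mathcal I^u\subset\mathbb Z^d$, whose vacant set $\mathcal V^u$ is the local limit of $\mathcal V_N^u$. It has a percolation threshold $u_\star\in(0,\infty)$ [Szn10, SS09]. After the work of Teixeira and Windisch [TW11], Černý and Teixeira [CT16] coupled the two models in macroscopic boxes and deduced that the diameter of a vacant component on the torus changes its behaviour at $u_\star$. Both phases are now well understood [DGRST23a, GRS25]:

- for $u>u_\star$ all components of $\mathcal V_N^u$ have polylogarithmic size;
- for $u<u_\star$ there is a giant component, and large components are locally unique.

These results concern a fixed non-critical level. Two questions raised in [DGRST23a] remain: whether the transition is continuous, and how wide the critical window is. The difficulty is that correlations decay like $|x|^{2-d}$. The usual decoupling inequalities compensate for this by changing $u$ slightly ("sprinkling"), which is not allowed at a critical point. The recent proof of continuity for Bernoulli percolation [KN24, Gou26] uses an inequality for independent edges, and does not apply here.

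We do not answer these questions for the whole vacant set at $u_\star$. We answer both, in every dimension $d\ge3$, for its planar sections. This is the setting in which $u_\star>0$ was first proved, and it retains the slow decay of correlations.

Let $\mathbb L=\mathbb Z^2\times\{0\}^{d-2}$, and define
$$\eta(u)=\mathbb P[0\text{ lies in an infinite component of }\mathcal V^u\cap\mathbb L],\qquad u_\circ=\sup\{u:\eta(u)>0\}.$$
By [SS09], $0<u_\circ\le u_\star$. Let $\mathbb L_N$ be the corresponding plane in $\mathbb T_N^d$, and let $\mathcal C_{u,N}^{\max}$ be a largest component of $\mathcal V_N^u\cap\mathbb L_N$.

**Theorem 1.1.** *There are $b,c>0$, depending only on $d$, with the following property. For every $u_0>0$ there is $C<\infty$ such that, with probability at least $1-CN^{-1/4}$:*

1. $\displaystyle\sup_{u\ge u_0}\big|N^{-2}|\mathcal C_{u,N}^{\max}|-\eta(u)\big|\le CN^{-c}$;
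2. *for all $u\ge u_\circ+N^{-b}$, no component of $\mathcal V_N^u\cap\mathbb L_N$ has diameter larger than $N^{1/16}$;*
3. *for all $u\le u_\circ-N^{-b}$, exactly one component has diameter larger than $N^{1/16}$.*

The proof gives (2) and (3) in all coordinate planes of the torus at once. So all these planes fragment at time $u_\circ N^d(1+O(N^{-b}))$.

The next two theorems describe the limiting model. Their constants depend only on $d$, except where indicated. We write $\eta_R(u)$ for the probability that $0$ is connected to $\ell^\infty$-distance $R$ in $\mathcal V^u\cap\mathbb L$.

**Theorem 1.2.** *The function $\eta$ is Hölder continuous on $[0,\infty)$. In particular $\eta(u_\circ)=0$. Moreover,*
$$c(u_\circ-u)^C\le\eta(u)\le C(u_\circ-u)^c\qquad(0\le u\le u_\circ),\tag{1.1}$$
$$cR^{-C}\le\eta_R(u_\circ)\le CR^{-c}\qquad(R\ge1).\tag{1.2}$$
*For every $\rho\ge1$ there is $c_\rho>0$ such that, for all integers $m,n\ge1$ with $1/\rho\le m/n\le\rho$,*
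$$c_\rho\le\mathbb P\big[\mathcal V^{u_\circ}\text{ crosses }[0,m]\times[0,n]\subset\mathbb L\text{ from left to right}\big]\le1-c_\rho.\tag{1.3}$$

A $*$-path in $\mathbb L$ is a path which may also use diagonal steps.

**Theorem 1.3.** *There are $\kappa\ge1$ and $\gamma>0$ such that, for $0<\varepsilon\le u_\circ/2$ and $R\ge1$,*
$$\eta_R(u_\circ+\varepsilon)+\mathbb P\big[0\text{ is joined to distance }R\text{ by a }*\text{-path in }\mathcal I^{u_\circ-\varepsilon}\cap\mathbb L\big]\le Ce^{-c(\varepsilon^\kappa R)^\gamma}.\tag{1.4}$$
*Conversely, (1.3) holds at the levels $u_\circ\pm\varepsilon$, with $c_\rho/2$ in place of $c_\rho$, as long as $m,n\le c'_\rho\,\varepsilon^{-2/\min(d-2,2)}$.*

For $d=3$ the correlation length thus lies between $c\varepsilon^{-2}$ and $C\varepsilon^{-\kappa}$. The exponent $2$ is the one predicted by Weinrib and Halperin [WH83, Wei84]. The lower bound excludes the exponent $4/3$ of planar Bernoulli percolation.

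The main ingredient is a decoupling inequality across scales in which the level does not move.

**Theorem 1.4.** *For every $\delta\in(0,1)$ there is an integer $K$ with the following property. Let $u\in[u_\circ/2,2u_\circ]$, let $r,n\ge1$ be integers, and put $r_i=K^{2i}r$. Suppose that each $E_i$ is an increasing or decreasing event, determined by $\mathcal I^u\cap\{y\in\mathbb L:r_i\le|y|_\infty\le2r_i\}$, of probability at most $1-\delta$. Then*
$$\mathbb P[E_1\cap\dots\cap E_n]\le2e^{-\delta^2n/8}.$$

The proof uses the soft local times of Popov and Teixeira [PT15], which are also the basis of [CT16]. At scale $r$, a change of level of order $r^{-(d-2)/2}$ has a bounded cost, as in the finite-size scaling argument of [CCFS86]. The inequality of [PT15] needs a sprinkling which is larger by a factor $\sqrt{\log r}$, because of a union bound. We remove this factor by writing the soft local time in terms of a harmonic function, and we treat arbitrarily many sets at once. Other refinements of [PT15] can be found in [AP18, BGP19].

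The remaining ingredients are the crossing theorem of Köhler-Schindler and Tassion [KST23], the tree renormalisation of [Szn12, Rát15], and the OSSS inequality [OSSS05], used as in [DRT19]. Applying the last to a finite-range approximation follows Muirhead's treatment of Gaussian fields [Mui24]. Finite-range approximations of interlacements were developed in [DGRST23b]. Related planar results are known for Boolean models [ATT18] and Gaussian fields [MRV23]. Baldasso [Bal26] gives abstract conditions excluding critical percolation in the plane; in his Gaussian example they require a much faster decay than the $|x|^{-1}$ of dimension three.

The paper is organised as follows. Section 2 fixes notation and collects known facts. Section 3 couples interlacements with independent excursions. Section 4 deduces Theorem 1.4 and a finite-size criterion. Section 5 treats the critical level, and Section 6 proves a polynomial sharp threshold. The proofs of Theorems 1.1–1.3 are completed in Section 7. The appendix contains a moment bound for additive functionals.

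## 2. Notation and some results

From now on $|\cdot|$, dist and diam refer to the $\ell^\infty$-norm, and $B(x,r)$ is the corresponding closed ball. We identify $\mathbb L$ with $\mathbb Z^2$, and write $\Lambda_r(x)=B(x,r)\cap\mathbb L$ and $\Lambda_r=\Lambda_r(0)$. We set
$$\beta=\frac{d-2}2,\qquad I=[u_\circ/4,4u_\circ],\qquad I'=[u_\circ/2,2u_\circ].$$
The constants $c,C$ may change from line to line and depend only on $d$, unless stated otherwise.

Let $P_x$ be the law of the simple random walk on $\mathbb Z^d$. For a set $K$, let $H_K$ be the entrance time, $\tilde H_K$ the first positive time in $K$, and $T_K$ the exit time. We write $g$ for the Green function, and $g_K$ for the Green function of the walk killed on $K$. For finite $K$, put $e_K(y)=P_y[\tilde H_K=\infty]\mathbf 1\{y\in K\}$ and $\operatorname{cap}(K)=\sum_ye_K(y)$. Recall from [Law91] that
$$g(x,y)\le C(1+|x-y|)^{2-d},\qquad P_x[H_K<\infty]=\sum_yg(x,y)e_K(y),\qquad\operatorname{cap}(B(0,r))\le Cr^{d-2}\quad(r\ge1).$$

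The set $\mathcal I^u\cap K$ is distributed as the trace on $K$ of a Poisson process of walks with intensity $u\sum_ye_K(y)P_y$. The law of $\mathcal I^u$ is invariant under lattice isometries and satisfies the FKG inequality [Tei09]. If $E,E'$ are determined by disjoint finite sets $K,K'$, then for bounded $u$ [Szn10, (2.15)]
$$|\operatorname{Cov}(\mathbf 1_E,\mathbf 1_{E'})|\le C\operatorname{cap}(K)\operatorname{cap}(K')\operatorname{dist}(K,K')^{2-d}.\tag{2.1}$$

We need the following coupling with the torus. If $u$ lies in a compact subset of $(0,\infty)$ and $N$ is large, then one can arrange that
$$\mathcal V^{u+N^{-1/8}}\subset\mathcal V_N^u\subset\mathcal V^{u-N^{-1/8}}\quad\text{on }B(0,N/4)\tag{2.2}$$
with probability at least $1-Ce^{-N^c}$. The constants depend on the compact set. For fixed $u$ this is contained in [CT16, Theorem 4.1]. The version in [PRS23] has an error that is explicit in $u$, which gives the uniformity.

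We regard an event as a family of occupied sets $J\subset\mathbb L$, and write $\mathbb P_u[E]=\mathbb P[\mathcal I^u\cap\mathbb L\in E]$. The words increasing and decreasing refer to $J$. A *v-path* is a nearest-neighbour path in $\mathbb L\setminus J$, and an *o-path* is a $*$-path in $J$.

For $\sigma\in\{\mathrm v,\mathrm o\}$, let $\mathsf A^\sigma(r,R)$ be the event that a $\sigma$-path in $\{r\le|y|\le R\}$ joins $\{|y|=r\}$ to $\{|y|=R\}$. Put $\mathsf A_r^\sigma=\mathsf A^\sigma(r,2r)$. Let $\mathsf C(m,n)$ be the event that a v-path crosses $[0,m]\times[0,n]$ from left to right. We use three planar facts, see [Kes82] for the first two.

- (P1) $\mathsf C(m,n)$ fails if and only if an o-path crosses the rectangle from top to bottom.
- (P2) Every finite vacant component is surrounded by an o-circuit.
- (P3) On $\mathsf A_r^\sigma$, one of the four rotations of $[r,2r]\times[-2r,2r]$ is crossed by a $\sigma$-path in the short direction.

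Declare an edge of $\mathbb L$ open if both its endpoints are vacant. This bond percolation is symmetric and positively associated. By [KST23, Theorem 1], for each integer $\rho\ge1$ there is therefore an increasing homeomorphism $\psi_\rho$ of $[0,1]$ such that
$$\mathbb P_u[\mathsf C(2\rho n,2n)]\ge\psi_\rho\big(\mathbb P_u[\mathsf C(2n,2\rho n)]\big)\qquad\text{for all }u\text{ and }n\ge1.\tag{2.3}$$

**Lemma 2.1.** *Let $E$ be determined by a finite set $K$, let $u,v\ge0$, and put $q=(u-v)^2\operatorname{cap}(K)/u$ if $u>0$. Then $|\mathbb P_v[E]-\mathbb P_u[E]|\le|u-v|\operatorname{cap}(K)$. If $u>0$, then also*
$$\mathbb P_v[E]^2\le e^q\,\mathbb P_u[E],\qquad|\mathbb P_v[E]-\mathbb P_u[E]|\le\sqrt{e^q-1}.$$

*Proof.* The first bound is the expected number of walks with label between $u$ and $v$. If $M$ is the number of walks, the density of the process at level $v$ with respect to that at level $u$ is $(v/u)^Me^{-(v-u)\operatorname{cap}(K)}$. Its second moment is $e^q$, and the other two bounds follow by Cauchy–Schwarz. ∎

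## 3. Coupling with independent excursions

A *block* is a triple $(A,U,\ell)$. Here $A\subset\mathbb L$ is finite and non-empty, $\ell\ge100$ is an integer, and $U\subset\mathbb Z^d$ is a finite set containing $A^\ell=\{x:\operatorname{dist}(x,A)<\ell\}$. We require that either $U=A^\ell$, or $\operatorname{diam}A\le8\ell$. In the second case the block is called *round*.

For $y\in A$ put $e(y)=P_y[T_U<\tilde H_A]$, which is positive. The Dirichlet principle, applied to the test function $(1-\operatorname{dist}(\cdot,A)/\ell)_+$, gives for round blocks
$$\operatorname{cap}(A)\le\sum_{y\in A}e(y)\le C\ell^{d-2}.\tag{3.1}$$

Define a measure on finite paths by
$$\mu=\sum_{y\in A}e(y)\,P_y\big[(X_k)_{k\le T_U}\in\cdot\,\big].$$
Take a Poisson process of pairs $(w,t)$, $t\ge0$, with intensity $\mu\otimes dt$. Let $\mathcal J^v$ be the set of points of $A$ visited by the paths with label $t\le v$.

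A family of blocks $(A_i,U_i,\ell_i)_{i\le n}$ is *separated* if the sets $U_i$ are pairwise disjoint and non-adjacent. For such a family put $A=\bigcup A_i$ and $U=\bigcup U_i$, and let $\partial U$ be the outer boundary of $U$. The functions $e$ of the blocks combine to one function on $A$. For $x\in\partial U$ define
$$\pi(x)=\sum_{y\in A}e(y)P_y[X_{T_U}=x],\qquad V(x)=\sum_{i\le n}\ell_i^\beta\operatorname{dist}(x,A_i)^{2-d}.$$

**Theorem 3.1.** *Let $u\in I$, and consider a separated family of blocks. There is a coupling of $\mathcal I^u$, independent processes $\mathcal J_1,\dots,\mathcal J_n$ attached to the blocks, and random variables $Z_i\ge0$, such that*
$$\mathcal J_i^{u-Z_i}\subset\mathcal I^u\cap A_i\subset\mathcal J_i^{u+Z_i}\qquad(i\le n).\tag{3.2}$$
*If $n=1$ and $0<\varepsilon\le1$, then*
$$\mathbb P[Z_1>\varepsilon]\le C|U|\exp\{-c\varepsilon^2\ell_1^{d-2}\}.\tag{3.3}$$
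*If all blocks are round and $0\le\lambda\le c/\max V$, then*
$$\mathbb E\exp\Big\{\lambda\sum_{i\le n}\ell_i^\beta Z_i\Big\}\le2^n\exp\Big\{C\lambda^2\sum_{x\in\partial U}\pi(x)V(x)^2\Big\}.\tag{3.4}$$

*Proof.* **Construction.** Cut each walk of the interlacement into its successive excursions from $A$ to $\partial U$. These contain all its visits to $A$. Let $\omega$ be the union of independent Poisson processes attached to the blocks, together with a unit-rate Poisson process on $\{\dagger\}\times[0,\infty)$.

Put $G_0(y)=u\,e_A(y)/e(y)$. The paths $w$ with $(w,t)\in\omega$ and $t\le G_0(w_0)$ form a Poisson process with intensity $u\sum_ye_A(y)P_y[(X_k)_{k\le T_U}\in\cdot\,]$. We use them, in a uniformly random order, as the first excursions of the walks. The remaining points, with labels lowered by $G_0$, form an independent copy of $\omega$.

The later excursions are generated one walk after another. If the current excursion ends at $x$, the next one has density
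$$w\mapsto q(x,w_0),\qquad q(x,y)=\frac{P_x[H_A<\infty,\ X_{H_A}=y]}{e(y)},$$
with respect to $\mu$. The remaining mass $P_x[H_A=\infty]$ is assigned to $\dagger$, which ends the walk.

We sample from this density by soft local times [PT15, Section 4]. That is, we raise a multiple $\xi$ of the density until its graph meets a point of the Poisson process, and we select this point. Then $\xi$ is a standard exponential variable, the selected point has the required law, and the remaining points, lowered by the graph, form a fresh Poisson process. These three objects are independent.

Let $x_{j,k}$ be the endpoint of the $k$-th excursion of the $j$-th walk. When all walks have ended, the excursions used are exactly those with $t\le G(w_0)$, where
$$G(y)=G_0(y)+\sum_{j,k}\xi_{j,k}\,q(x_{j,k},y).$$
The $\xi_{j,k}$ are i.i.d. standard exponentials, independent of the excursions. Thus (3.2) holds with $Z_i=\max_{A_i}|G-u|$.

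**The mean.** The quantity $m(y)=e(y)\,\mathbb EG(y)$ is the expected number of excursions starting at $y$. Let $\hat g$ be the Green function killed outside $U$. Counting visits to $y'\in A$ gives
$$\sum_ym(y)\hat g(y,y')=u\sum_ye_A(y)g(y,y')=u.$$
The last-exit decomposition gives $\sum_ye(y)\hat g(y,y')=1$. The restriction of $\hat g$ to $A\times A$ is positive definite, so $m=ue$. Hence $\mathbb EG\equiv u$, and the expected number of excursions ending at $x$ is $u\pi(x)$.

**A harmonic function.** Put
$$S_i=\{z:\operatorname{dist}(z,A_i)=\lfloor\ell_i/2\rfloor\},\qquad W_i=\{z:\ell_i/4\le\operatorname{dist}(z,A_i)\le3\ell_i/4\}.$$
For $y\in A_i$ and $x\in\partial U$, reversal of paths and the Markov property at $H_{S_i}$ give
$$q(x,y)=\sum_{z\in S_i}\chi(y,z)\,g_A(z,x),\qquad\chi(y,z)=\frac{P_y[H_{S_i}<\tilde H_A,\ X_{H_{S_i}}=z]}{e(y)}.$$

We claim that $\sum_z\chi(y,z)\le C$. It suffices to show that $P_z[T_{U_i}<H_{A_i}]\ge c$ for $z\in S_i$. With probability $1/(2d)$ the walk leaves $B(z,\ell_i/4)$ through a face which is orthogonal to the third axis and points away from $\mathbb L$. It has not visited $A_i$ by then. By the gambler's ruin estimate, for any $M\ge1$ its third coordinate then reaches absolute value $M\ell_i$ before $0$ with probability at least $1/(5M)$. If $U_i=A_i^{\ell_i}$, the choice $M=1$ proves the claim. If the block is round, take $M$ to be a large constant. By (3.1) the walk then avoids $A_i$ forever with probability at least $1/2$.

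Define
$$\Gamma(z)=\sum_{j,k}\xi_{j,k}\,g_A(z,x_{j,k}),\qquad\bar\Gamma=\Gamma-\mathbb E\Gamma.$$
Then $G(y)-u=\sum_z\chi(y,z)\bar\Gamma(z)$, so that
$$Z_i\le C\max_{S_i}|\bar\Gamma|.\tag{3.5}$$

No $x_{j,k}$ lies in $U$, so $\bar\Gamma$ is harmonic on $U\setminus A$. The exit distribution from the centre of a Euclidean ball of radius $\rho$ is bounded by $C\rho^{1-d}$ [Law91, Lemma 1.7.4]. Averaging over radii between $\ell_i/10$ and $\ell_i/6$ gives $|\bar\Gamma(z)|\le C\ell_i^{-d}\sum_{W_i}|\bar\Gamma|$ for $z\in S_i$. For a round block $|W_i|\le C\ell_i^d$, and hence
$$Z_i\le\frac{C_0}{|W_i|}\sum_{z\in W_i}|\bar\Gamma(z)|.\tag{3.6}$$
This bound replaces the union bound over the points of $A_i$.

**Exponential moments.** Fix $z_i\in W_i$ and $a_i\in\mathbb R$. For $x\in\partial U$ put
$$f(x)=\sum_i|a_i|\,g_A(x,z_i),\qquad F(x)=\sum_i|a_i|\,g(x,z_i).$$
The endpoints $x_1,x_2,\dots$ of the excursions of one walk form a killed Markov chain. The quantity $g_A(x_k,z)$ is the conditional expectation of the number of visits to $z$ between the $k$-th excursion and the next. These time intervals are disjoint, so
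$$E\Big[\sum_{l\ge k}f(x_l)\,\Big|\,x_k=x\Big]\le F(x).$$

The variable $\sum_ia_i\Gamma(z_i)$ is compound Poisson. It has $u\operatorname{cap}(A)$ summands on average, each bounded in absolute value by a copy of $\Psi=\sum_k\xi_kf(x_k)$. If $\max F\le1/2$, Lemma A.1 gives
$$\log\mathbb E\exp\Big\{\sum_ia_i\bar\Gamma(z_i)\Big\}\le u\operatorname{cap}(A)\,E[e^\Psi-1-\Psi]\le2u\sum_x\pi(x)f(x)F(x).\tag{3.7}$$
We also note that $|x-z_i|\ge\operatorname{dist}(x,A_i)/4\ge\ell_i/4$ for $x\in\partial U$.

Suppose first that $n=1$. Then $F\le C|a_1|\ell_1^{2-d}$. Counting visits to $z_1$ gives
$$\sum_x\pi(x)g_A(x,z_1)\le\sum_ye_A(y)g(y,z_1)\le1.$$
So (3.7) is at most $Ca_1^2\ell_1^{2-d}$ whenever $|a_1|\le c\ell_1^{d-2}$. The exponential Chebyshev inequality with $a_1=\pm c'\varepsilon\ell_1^{d-2}$, together with (3.5) and a union bound over $S_1$, proves (3.3).

Now suppose that all blocks are round. By (3.6), Jensen's inequality and $e^{|t|}\le e^t+e^{-t}$, the left side of (3.4) is at most
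$$2^n\max\ \mathbb E\exp\Big\{\sum_ia_i\bar\Gamma(z_i)\Big\},$$
where the maximum runs over $z_i\in W_i$ and $a_i=\pm C_0\lambda\ell_i^\beta$. For these coefficients $f\le F\le C\lambda V$, and (3.7) proves (3.4). ∎

## 4. Decoupling without sprinkling

For a monotone event $E$, let $\varsigma=1$ if it is increasing and $\varsigma=-1$ if it is decreasing. Suppose that $E$ is determined by the set $A_i$ of one block. By (3.2),
$$\{\mathcal I^u\in E,\ Z_i\le t\}\subset\{\mathcal J_i^{u+\varsigma t}\in E\}.\tag{4.1}$$
Applying Theorem 3.1 to this block alone, at the level $u+2\varsigma t\in I$, gives
$$\mathbb P[\mathcal J_i^{u+\varsigma t}\in E]\le\mathbb P_{u+2\varsigma t}[E]+\mathbb P[Z'>t],\tag{4.2}$$
where $Z'$ is the error variable of that one-block coupling.

*Proof of Theorem 1.4.* Let $K$ be a large even integer. Take the separated round blocks
$$A_i=\{y\in\mathbb L:r_i\le|y|\le2r_i\},\qquad U_i=\{x:r_i/K<|x|<Kr_i\},\qquad\ell_i=r_i/2.$$
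The set $\partial U$ is contained in the spheres $\Sigma_m=\{|x|=Kr_m\}$, $0\le m\le n$. Summing separately over $i\le m$ and $i>m$, we find that on $\Sigma_m$
$$V\le C\big(r_m^\beta(Kr_m)^{-2\beta}+r_{m+1}^{-\beta}\big)\le CK^{-\beta}(Kr_m)^{-\beta}.$$

Only excursions from $A_m$ and $A_{m+1}$ can end on $\Sigma_m$. A walk from $A_{m+1}$ hits $\Sigma_m$ with probability at most $CK^{-2\beta}$. So (3.1) gives $\pi(\Sigma_m)\le C(Kr_m)^{2\beta}$, and hence $\sum\pi V^2\le CnK^{-2\beta}$. For large $K$ we may take $\lambda=K^\beta$ in (3.4), and obtain
$$\mathbb E\exp\Big\{K^\beta\sum_i\ell_i^\beta Z_i\Big\}\le e^{Cn}.\tag{4.3}$$
The same bound, with $n=1$, holds for each block alone at any level in $I$.

Put $t_i=K^{-\beta/2}\ell_i^{-\beta}$, and call $i$ bad if $Z_i>t_i$. By (4.3), if $K$ is large in terms of $\delta$, the probability of at least $\delta n/4$ bad indices is at most $e^{-n}$. By (4.2), (4.3) and Lemma 2.1,
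$$\mathbb P[\mathcal J_i^{u+\varsigma_it_i}\in E_i]\le1-\delta+CK^{-\beta/2}+e^{C-K^{\beta/2}}\le1-\delta/2.$$
These $n$ events are independent. If all $E_i$ occur and fewer than $\delta n/4$ indices are bad, then by (4.1) at least $(1-\delta/4)n$ of them occur. By Hoeffding's inequality this has probability at most $e^{-\delta^2n/8}$. ∎

The second application is a finite-size criterion whose hypothesis and conclusion are at the same level.

**Proposition 4.1.** *There are $\delta_0,\gamma>0$ with the following property. If $u\in I'$, $\sigma\in\{\mathrm v,\mathrm o\}$ and $\mathbb P_u[\mathsf A_r^\sigma]\le\delta_0$ for some $r\ge1$, then for all $R\ge1$*
$$\mathbb P_u[\text{a }\sigma\text{-path joins }0\text{ to distance }R]\le C\exp\{-c(R/r)^\gamma\}.\tag{4.4}$$

*Proof.* For bounded $r$, the probability of $\mathsf A_r^\sigma$ is bounded below uniformly in $u\in I'$. By decreasing $\delta_0$ at the end, we may therefore assume that $r$ exceeds any given constant.

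Put $L_k=24^kr$. Suppose that $x\in L_{k+1}\mathbb Z^2$ and that $x+\mathsf A^\sigma_{L_{k+1}}$ occurs. Considering the two ends of the crossing, we find $x',x''\in L_k\mathbb Z^2$ with
$$|x'-x|=L_{k+1},\qquad|x''-x|=2L_{k+1},$$
such that $x'+\mathsf A_{L_k}^\sigma$ and $x''+\mathsf A_{L_k}^\sigma$ both occur. There are at most $C_1=128\cdot24^2$ choices for this pair.

Iterating from $\mathsf A_{L_n}^\sigma$ gives a binary tree with $m=2^n$ leaves $y_i$, such that every $y_i+\mathsf A_r^\sigma$ occurs. There are at most $C_1^m$ such trees.

Fix a tree, and take the round blocks $A_i=\Lambda_{2r}(y_i)$, $\ell_i=r$, $U_i=A_i^r$. The descendants of a vertex of level $k$ lie within distance $3L_k$ of it. So if two leaves have their last common ancestor at level $k+1$, the sets $U_i\cup\partial U_i$ belonging to them are at distance at least
$$L_{k+1}-6L_k-6r\ge L_{k+1}/2.$$
Each leaf is in this relation with $2^k$ others. The family is therefore separated, and
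$$V\le r^\beta\Big(r^{2-d}+\sum_{k\ge0}2^k(L_{k+1}/2)^{2-d}\Big)\le Cr^{-\beta},\qquad\sum_x\pi(x)\le Cmr^{2\beta}.$$

Let $S$ be a large constant and $t=Sr^{-\beta}$, and call $i$ bad if $Z_i>t$. For $r$ large in terms of $S$, we may use (3.4) with $\lambda$ a small multiple of $S$. It shows that at least half of the indices are bad with probability at most $(2e^{-cS^2})^m$. It also gives $\mathbb P[Z'>t]\le2e^{-cS^2}$ in (4.2). Hence, by Lemma 2.1,
$$\mathbb P[\mathcal J_i^{u+\varsigma t}\in y_i+\mathsf A_r^\sigma]\le p:=\sqrt{\delta_0}\,e^{CS^2}+2e^{-cS^2}.$$
By (4.1), independence and a union bound over the trees,
$$\mathbb P_u[\mathsf A_{L_n}^\sigma]\le C_1^m\big((2e^{-cS^2})^m+2^mp^{m/2}\big).$$
Choose first $S$ large and then $\delta_0$ small, so that the right side is at most $2e^{-m}$. Taking the largest $n$ with $2L_n\le R$ proves (4.4) with $\gamma=\log2/\log24$. For $R<2r$ the bound is trivial. ∎

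## 5. Crossings at the critical level

We use the following chain of rectangles. Let $Q_j=[0,2^{j+1}]\times[0,2^j]$ for even $j$, and $Q_j=[0,2^j]\times[0,2^{j+1}]$ for odd $j$. Let $\mathsf H_j$ be the event that a v-path crosses $Q_j$ in the long direction. Such crossings of $Q_j$ and $Q_{j+1}$ intersect. By (P1),
$$\mathbb P_u[\mathsf H_j^c]\le C2^j\,\mathbb P_u[\text{an o-path joins }0\text{ to distance }2^j].\tag{5.1}$$

**Lemma 5.1.** *For all $r\ge1$ and $\sigma\in\{\mathrm v,\mathrm o\}$, we have $\mathbb P_{u_\circ}[\mathsf A_r^\sigma]\ge\delta_0$.*

*Proof.* Otherwise, by Lemma 2.1, $\mathbb P_u[\mathsf A_r^\sigma]<\delta_0$ for all $u$ in a neighbourhood of $u_\circ$.

If $\sigma=\mathrm v$, then (4.4) gives $\eta(u)=0$ for some $u<u_\circ$. If $\sigma=\mathrm o$, then (4.4), (5.1) and the Borel–Cantelli lemma show that, for some $u>u_\circ$, all but finitely many $\mathsf H_j$ occur. There is then an infinite v-path, so $\eta(u)>0$. Both conclusions contradict the definition of $u_\circ$. ∎

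**Proposition 5.2.** *The box-crossing property (1.3) holds. Moreover, there is $\alpha>0$ such that, for $\sigma\in\{\mathrm v,\mathrm o\}$ and $1\le r<R$,*
$$\mathbb P_{u_\circ}[\mathsf A_r^\sigma]\le1-c,\qquad\mathbb P_{u_\circ}[\mathsf A^\sigma(r,R)]\le C(r/R)^\alpha.\tag{5.2}$$

*Proof.* Apply Lemma 5.1 with $r=2n$. By (P3) and (P1), for all integers $\rho\ge4$,
$$\mathbb P_{u_\circ}[\mathsf C(2n,2\rho n)]\ge\delta_0/4,\qquad\mathbb P_{u_\circ}[\mathsf C(2\rho n,2n)]\le1-\delta_0/4.$$
Now (2.3) gives
$$\mathbb P_{u_\circ}[\mathsf C(2\rho n,2n)]\ge\psi_\rho(\delta_0/4)>0,\qquad\mathbb P_{u_\circ}[\mathsf C(2n,2\rho n)]\le\psi_\rho^{-1}(1-\delta_0/4)<1.$$
This implies (1.3), by monotonicity in the side lengths. Rectangles of bounded size cause no problem, since each is entirely vacant, or entirely occupied, with positive probability.

By (1.3) and (P1), each of the four short crossings in (P3) fails with probability at least $c$. The FKG inequality gives the first bound in (5.2). Finally, $\mathsf A^\sigma(r,R)$ implies $\mathsf A^\sigma_{K^{2i}r}$ whenever $2K^{2i}r\le R$. So Theorem 1.4 gives the second bound. ∎

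## 6. A polynomial sharp threshold

Whole interlacement trajectories are too long to be used as variables in a decision tree. We replace them by excursions out of a thin neighbourhood of the plane.

**Proposition 6.1.** *There is $\theta\in(0,1)$ such that, as $R\to\infty$,*
$$\mathbb P_{u_\circ+3R^{-\theta}}[\mathsf A_R^{\mathrm v}]\to0,\qquad\mathbb P_{u_\circ-3R^{-\theta}}[\mathsf A_R^{\mathrm o}]\to0.$$

*Proof.* Put $\varepsilon=R^{-\theta}$, with $\theta\le1/24$ to be chosen. Take the block $A=\Lambda_{4R}$, $\ell=\lfloor R^{1/6}\rfloor$, $U=A^\ell$.

An excursion has ended by the time its third coordinate reaches $\pm\ell$. So the $\mu$-mass of excursions with more than $h=\ell^3$ steps is at most $CR^2e^{-c\ell}$. Discard these, and write $\tilde{\mathcal J}^v$ for the set covered by the others. Since $\varepsilon^2\ell\ge cR^{1/12}$, Theorem 3.1 shows that for $u\in I$ and large $R$ we can arrange
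$$\tilde{\mathcal J}^{u-\varepsilon}\subset\mathcal I^u\cap A\subset\tilde{\mathcal J}^{u+\varepsilon}\tag{6.1}$$
with probability at least $1-1/R$.

For non-empty $D\subset A$, let $\mu_D$ be the mass of the retained excursions whose trace on $A$ is $D$. Only sets of diameter at most $h$ have positive mass. Let $\omega_D$ indicate that such an excursion has label at most $v$. These are finitely many independent Bernoulli variables, with parameters $p_D=1-e^{-v\mu_D}$, and they determine $\tilde{\mathcal J}^v$.

Put $\phi(v)=\mathbb P[\tilde{\mathcal J}^v\in\mathsf A_R^\sigma]$. We consider $v\in[u_\circ+\varepsilon,u_\circ+2\varepsilon]$ if $\sigma=\mathrm v$, and $v\in[u_\circ-2\varepsilon,u_\circ-\varepsilon]$ if $\sigma=\mathrm o$. By (6.1) at $u_\circ$, the bounds (5.2) hold for $\tilde{\mathcal J}^v$, for annuli inside $A$, up to an error $1/R$. In particular $\phi(v)\le1-c$.

Choose $k$ uniformly in $\{R,\dots,2R\}$. Explore the $\sigma$-clusters of $\{|y|=k\}$ inside the annulus $\{R\le|y|\le2R\}$. To inspect a site, reveal all $\omega_D$ for which $D$ contains it. This procedure decides whether $\mathsf A_R^\sigma$ occurs.

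Fix $D$ and $y\in D$. If $\omega_D$ is revealed, then either $\big||y|-k\big|\le R^{3/4}$, or the event $y+\mathsf A^\sigma(h+1,\lfloor R^{3/4}\rfloor)$ occurs, and its annulus lies in $A$. Since $h\le R^{1/2}$, each variable is revealed with probability at most $CR^{-a}$, where $a=\min(\alpha,1)/4$.

The OSSS inequality [OSSS05] concerns Boolean functions of independent variables. It bounds the variance by the sum, over the variables, of the probability of being revealed times the probability that resampling changes the value. Thus
$$\phi(1-\phi)\le CR^{-a}\sum_D2p_D(1-p_D)\,\mathbb P[D\text{ is pivotal}].$$
Russo's formula reads
$$|\phi'(v)|=\sum_D\mu_D(1-p_D)\,\mathbb P[D\text{ is pivotal}].$$
As $p_D\le v\mu_D$ and $1-\phi\ge c$, we obtain $|\phi'|\ge cR^a\phi$ on the interval under consideration.

Take $\theta=\min(a/2,1/24)$. By integration, $\phi\le\exp\{-cR^{a/2}\}$ at the end of the interval which is farther from $u_\circ$. A last application of (6.1), at the level $u_\circ\pm3\varepsilon$, finishes the proof. ∎

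## 7. Proofs of the main results

*Proof of Theorem 1.3.* Put $\kappa=1/\theta$. By Proposition 6.1 and monotonicity, there is $r\le C\varepsilon^{-\kappa}$ with
$$\mathbb P_{u_\circ+\varepsilon}[\mathsf A_r^{\mathrm v}]\le\delta_0,\qquad\mathbb P_{u_\circ-\varepsilon}[\mathsf A_r^{\mathrm o}]\le\delta_0.$$
Proposition 4.1 gives (1.4).

A planar rectangle with sides at most $r$ has capacity at most $Cr^{\min(d-2,2)}$. So the last statement of the theorem follows from (1.3) and the last bound of Lemma 2.1. ∎

*Proof of Theorem 1.2.* We have proved (1.3), and the upper bound in (1.2) follows from (5.2). We next show that
$$0\le\eta_s(u)-\eta(u)\le Cs^{-c}\qquad\text{for all }u\ge0,\ s\ge1.\tag{7.1}$$
We may assume that $s$ is large. Put $\varepsilon=s^{-1/(2\kappa)}$.

Suppose first that $u\le u_\circ-\varepsilon$. If the component of $0$ is finite and reaches distance $s$, then by (P2) some o-circuit around it passes through a point $(n,0)$ with $n\ge1$. This circuit reaches distance at least $(n\vee s)/2$ from that point. By (1.4),
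$$\eta_s(u)-\eta(u)\le C\sum_{n\ge1}\exp\{-c(n\vee s)^{\gamma/2}\}\le C/s.$$
If instead $u\ge u_\circ-\varepsilon$, put $s'=\lceil\varepsilon^{-1/4}\rceil$. Lemma 2.1 and (5.2) give
$$\eta_s(u)\le\eta_{s'}(u_\circ)+C(s')^2\varepsilon\le C\varepsilon^c.$$
This proves (7.1).

By (7.1) and Lemma 2.1,
$$|\eta(u)-\eta(v)|\le Cs^{-c}+Cs^2|u-v|\qquad\text{for every }s\ge1.$$
Optimising in $s$ gives Hölder continuity. Since $\eta$ vanishes above $u_\circ$, we get $\eta(u_\circ)=0$ and the upper bound in (1.1).

For the lower bounds, note that $\mathbb P_u[\mathsf H_j]\ge c$ for all $j$ and all $u\le u_\circ$, by (1.3). If $Q_0$ is vacant and $\mathsf H_1,\dots,\mathsf H_j$ occur, then $0$ is connected to distance $2^j$. The FKG inequality gives the lower bound in (1.2).

Now let $u=u_\circ-\varepsilon$. By monotonicity we may assume $\varepsilon\le u_\circ/2$. When $2^j\ge\varepsilon^{-2\kappa}$, (5.1) and (1.4) give $\mathbb P_u[\mathsf H_j^c]\le C2^j\exp\{-c2^{j\gamma/2}\}$. So the product of $\mathbb P_u[\mathsf H_j]$ over these $j$ is at least $c$. There are at most $C(1+|\log\varepsilon|)$ other indices, and FKG gives $\eta(u)\ge c\varepsilon^C$. ∎

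*Proof of Theorem 1.1.* Constants may now depend on $u_0$, and we may assume that $N$ is large. Put
$$s=\lfloor N^{1/16}\rfloor,\qquad t=\lfloor s/2\rfloor,\qquad b=\frac1{32\kappa}.$$
Partition $\mathbb L_N$ into a bounded number of sets, each contained in a translate of $\Lambda_{N/8}$. We apply (2.2) around each of them.

By (1.4) and a union bound, the following two statements hold with probability at least $1-Ce^{-N^c}$:

- at level $u_\circ+N^{-b}$ there is no v-path in $\mathbb L_N$ of diameter at least $t$;
- at level $u_\circ-N^{-b}$ there is no o-path in $\mathbb L_N$ of diameter at least $t$.

This probability allows a further union bound over all coordinate planes. The first statement gives (2), by monotonicity.

Assume the second statement, and let $u\le u_\circ-N^{-b}$. By (P1), every rectangle with sides $t$ and $4t$ is crossed by a v-path in the long direction. Two horizontal rectangles which differ by a unit shift both form a cross with a common vertical one, and vice versa. So all these crossings belong to a single component, whose diameter is of order $N$. By (P3), a v-path from any point to distance $2t$ crosses one of the rectangles in the short direction, and hence meets this component. As $2t\le s$, this proves (3).

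It remains to prove (1). Let $Y(u)$ be the number of points of $\mathbb L_N$ which are connected to distance $s$ in $\mathcal V_N^u\cap\mathbb L_N$. We always have
$$|\mathcal C_{u,N}^{\max}|\le Y(u)+(2s+1)^2.$$
On the event above, we also have $|\mathcal C_{u,N}^{\max}|\ge Y(u)$ for $u\le u_\circ-N^{-b}$. For larger $u$ we have $\eta(u)\le CN^{-c}$, so no lower bound is needed. It is therefore enough to show that $N^{-2}Y$ is uniformly close to $\eta$.

For interlacements, (2.1) shows that the corresponding count over a subset of $\Lambda_{N/8}$ has variance at most $Cs^4N^3$. The count is monotone in the vacant set. So (2.2) and Chebyshev's inequality give, for each $u\in[u_0,u_0+2u_\circ]$,
$$\eta_s(u+N^{-1/8})-CN^{-1/8}\le N^{-2}Y(u)\le\eta_s(u-N^{-1/8})+CN^{-1/8}$$
with probability at least $1-CN^{-1/2}$. By (7.1) and Hölder continuity, both bounds are within $CN^{-c}$ of $\eta(u)$.

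Take a union bound over a grid of mesh $N^{-1/4}$ in this interval. The monotonicity of $Y$ and the Hölder continuity of $\eta$ extend the estimate to all $u\ge u_0$. This proves (1). ∎

## Appendix A. A moment bound for additive functionals

The following is a form of Kac's moment formula.

**Lemma A.1.** *Let $(x_k)$ be a possibly killed Markov chain on a finite set, with any initial law. Let $(\xi_k)$ be independent standard exponential variables, independent of the chain. Let $f,F\ge0$ satisfy $E_x\sum_kf(x_k)\le F(x)\le1/2$ for every starting point $x$. Then $\Psi=\sum_k\xi_kf(x_k)$ satisfies*
$$E[e^\Psi-1-\Psi]\le2E\sum_kf(x_k)F(x_k).$$

*Proof.* Let $(Y_t)$ be the continuous-time chain with holding times $\xi_k$, so that $\Psi=\int_0^\infty f(Y_t)\,dt$. For $p\ge1$,
$$\Psi^p=p\int_0^\infty f(Y_t)\Big(\int_t^\infty f(Y_s)\,ds\Big)^{p-1}dt.$$
Put $m_p(x)=E_x\Psi^p$. By the Markov property, under any initial law,
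$$E\Psi^p=p\,E\sum_kf(x_k)\,m_{p-1}(x_k).$$
Induction gives $m_p\le p!\,2^{1-p}F$ for $p\ge1$. Hence
$$\frac{E\Psi^p}{p!}\le2^{2-p}E\sum_kf(x_k)F(x_k)\qquad(p\ge2).$$
Summing over $p\ge2$ proves the lemma. ∎
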